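# On the interlacing of maximal tori, whiskered tori and chaos in the planetary three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar and the spatial planetary three-body problem with *fixed* masses. For almost all small masses we find a set of positive measure filled by maximal KAM tori, each of which is a limit both of whiskered tori and of compact invariant sets with positive topological entropy. These maximal tori have Lebesgue density one at almost every periodic orbit of the first kind. The proof bounds from below resonant coefficients of arbitrarily high order, by continuing them at fixed frequencies to restricted problems with positive or negative mass.

## I. Introduction

The last volume of Poincaré's *Méthodes nouvelles* suggests a picture of the three-body problem in which stable and unstable motions are mixed at every scale [1, Ch. XXXIII]. The stable half of this picture is a theorem: when two light planets revolve around a star, maximal invariant tori fill a set of positive measure [2–5]. Pinzari [6] put the other half in the language of KAM theory, asking whether maximal tori co-exist with whiskered tori, possibly with chaotic zones between them. She singled out a retrograde configuration where both kinds of tori should occur, and Pinzari and Liu [7] proved that they do.

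These results place two families of tori in one region. They leave open the possibility that, for given masses, the problem is integrable in a small neighbourhood of each maximal torus. We prove the following (Theorem II.1 is the precise statement).

> **Theorem.** *For almost all small planetary masses, in the plane and in space, there is a set of positive measure filled by maximal tori with the following property. Every neighbourhood of each of them, on its own level of energy and angular momentum, contains whiskered tori and compact invariant sets of positive topological entropy.*

The flow on a maximal torus is minimal, so these unstable sets converge to the whole torus. In particular, the closure of the union of the supports of the ergodic measures with positive entropy has positive volume, and the problem is not Liouville integrable near any of these tori. We do not claim that the chaotic sets are uniformly hyperbolic, or that they have positive volume themselves.

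The difficulty is that a given torus is approached only by resonances whose order $q$ tends to infinity. At fixed masses, no finite order of perturbation theory controls their coefficients. Nor can one send both masses to zero at fixed frequencies, because the secular frequencies vanish with the masses. The proof has three steps.

1. A normal form isolates two resonant harmonics, of comparable orders $q$ and $q'$. It is uniform in $q$, and the masses serve as counterterms (Section III).
2. The parameters with given planar frequencies form a closed curve. This curve contains two circular restricted problems, in one of which the perturbing mass is negative. There the leading resonant coefficient is a sum of positive terms. Cartan's lemma carries the resulting lower bound back to the physical masses (Section IV).
3. The two harmonics give a fast pendulum coupled to a slow one. A minimization argument produces orbits with arbitrary itineraries that never leave the resonance, whatever the signature of the torsion (Section V).

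We close with the related literature. Whiskered tori at large inclinations go back to Jefferys and Moser [8], and periodic orbits accumulating on elliptic tori were found in [9]. Zehnder [10] proved that homoclinic points accumulate on the elliptic points of *generic* analytic area-preserving maps; his argument perturbs the map and does not apply to a given force law. In celestial mechanics, symbolic dynamics is known near parabolic motions [11] (see there also for motions near collision) and in the secular system [12]. Oscillatory motions can have maximal Hausdorff dimension in restricted problems [13], and Arnold diffusion occurs with four bodies [14]. We know of no earlier proof that chaos accumulates on a set of positive measure in the planetary problem.

As for the methods, analyticity in a parameter was used to destroy periodic tori in [15], and potential theory was applied to normal forms in [16]. Our normal form follows the counterterm approach of [17], Lemma IV.1 is Siegel's argument [18], and the minimization is in the tradition of Mather and Bessi [19].

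## II. Set up

### A. Reduction and orbits of the first kind

The star has mass $1$, the inner and outer planets have masses $m_1,m_2$, and $\beta_j=m_j/(1+m_j)$. With heliocentric positions $x_j\in\mathbb R^d$, $d=2,3$, and momenta $\beta_jv_j$, the Hamiltonian is

$$H=\sum_{j=1}^2\beta_j\Big(\frac{|v_j|^2}2-\frac{1+m_j}{|x_j|}\Big)+\beta_1\beta_2\,v_1\cdot v_2-\frac{m_1m_2}{|x_1-x_2|}.\tag{1}$$

Near circular, co-planar, prograde motions we use Poincaré coordinates if $d=2$, and the RPS coordinates of [5] if $d=3$. Both are real-analytic and canonical. They consist of $\Lambda_j=\beta_jL_j$, where $L_j=\sqrt{(1+m_j)a_j}$, of the mean longitudes $\lambda_j$, and of $d$ rectangular pairs with actions

$$\Gamma_1=\Lambda_1-G_1,\qquad\Gamma_2=\Lambda_2-G_2,\qquad\Gamma_3=G_1+G_2-G.$$

Here $G_1,G_2,G$ are the lengths of the individual and total angular momenta. Let $\varpi_1,\varpi_2,\varpi_3$ be the longitudes of the perihelia and of the node, and put

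$$t=\lambda_1-\lambda_2,\qquad z_j=\sqrt{\Gamma_j}\,e^{i(\lambda_2-\varpi_j)},\qquad w_j=\bar z_j .$$

Then $(\Lambda_1,t)$ and $(G,\lambda_2)$ are conjugate pairs, and $\lambda_2$ is cyclic. For $d=3$, $H$ is even in $(z_3,w_3)$, and $z_3=w_3=0$ is the planar problem.

Fix $H$ and $G$, and solve for $-\Lambda_1=K(z,w,t)$. On this reduced level, of dimension $2d+1$, we take $t$ as time. The equations become $\dot z=i\partial_wK$, $\dot w=-i\partial_zK$. The change of time affects neither invariant sets nor positivity of entropy.

We also need the planar equations with no integral fixed. In the variables $L_j$, $\zeta_j=z_j/\sqrt{\beta_j}$, $\bar\zeta_j=w_j/\sqrt{\beta_j}$, regarded as independent complex numbers, they are holomorphic in $m=(m_1,m_2)$ near $0$, axes included. Their time-$2\pi$ map $F$ in $\mathbb C^6$ is the *planar return map*.

At $m=0$ one has $\dot\zeta=i\nu\zeta$, where $\nu=n_2/(n_1-n_2)$ and the $n_j$ are the mean motions. If $\nu\notin\mathbb Z$, the implicit function theorem gives a unique solution with prescribed $L(0)$, with $\zeta$ small, and with $\zeta=\bar\zeta$ at $t=0$ and $t=\pi$. By reversibility it is $2\pi$-periodic. This is Poincaré's *orbit of the first kind*. We scale it so that $L_2(0)=1$ and label it by $u=(\nu,m_1,m_2)$, with $\nu$ computed from $L(0)$. We denote the orbit by $\mathcal O_u$ and its reduced level by $\mathcal M_u$.

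Fix bounded open intervals $\mathcal I,\mathcal J$ with closures in $(0,\infty)$, such that $3\nu,4\nu\notin\mathbb Z$ on $\overline{\mathcal I}$. Put

$$\mathcal U=\{u:\ \nu\in \mathcal I,\quad m_1/m_2\in \mathcal J,\quad 0<m_1,m_2<\mu_0\}.$$

### B. Frequencies and torsion

**Proposition II.1.** *For $\mu_0$ small enough the following hold.*

*(i) $\mathcal O_u$ is elliptic for $u\in\mathcal U$. Its planar frequencies $\omega_1>\omega_2$ and its vertical frequency $\omega_3$ are close to $\nu$. They and the $d\times d$ torsion matrix $T$ are real-analytic on $\mathcal U$.*

*(ii) Almost every $u_0\in\mathcal U$ has a neighbourhood on which $u\mapsto\omega\in\mathbb R^3$ is a diffeomorphism, and on which $T_{12}$ and the leading principal minors of $T$ do not vanish. There, in canonical coordinates depending analytically on $\omega$,*

$$K=\sum_{j\le d}\omega_jI_j+\tfrac12I\cdot T(\omega)I+O_6(z,w),\qquad I=zw:=(z_jw_j)_j.\tag{2}$$

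*(iii) The planar frequencies continue analytically to small real $m\ne0$ of any signs. The parameters at which they take given values form a closed curve $u(\omega_1,\omega_2,\psi)$, $\psi\in\mathbb R/2\pi\mathbb Z$, and $(\omega_1,\omega_2,\psi)$ are real-analytic coordinates. Along the curve, the spectrum of $DF$ at $\mathcal O_u$ is $\{e^{\pm2\pi i\omega_1},e^{\pm2\pi i\omega_2},1,1\}$.*

*For $j=1,2$, the curve contains a point with $m_2=0$, $m_1=\mu_j(\omega_1,\omega_2)$, at which $\omega_j$ is the frequency of the massless outer planet. Moreover $\mu_j\neq0$, $\mu_j=O(\mu_0)$ and $\partial\mu_j/\partial\omega_{3-j}\ne0$.*

The proof uses only classical secular theory and is in the Appendix. We use $\omega_3$ as a parameter also when $d=2$.

### C. The result

A *maximal torus* is a real-analytic invariant $(d+1)$-torus in $\mathcal M_u$ with Diophantine linear flow. A *whiskered torus* is a differentiable invariant $d$-torus with quasi-periodic flow, having one exponentially contracted and one exponentially expanded normal direction.

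We call a maximal torus *interlaced* if each of its neighbourhoods in $\mathcal M_u$ contains a whiskered torus and a compact invariant set of positive topological entropy.

**Theorem II.1.** *Let $d=2$ or $3$. There is $\mu_0>0$ such that, for almost every $u\in\mathcal U$, the interlaced tori cover a subset of $\mathcal M_u$ of Lebesgue density one at $\mathcal O_u$. Consequently, for almost every pair of masses occurring in $\mathcal U$, they cover a set of positive measure in the reduced phase space.*

From now on we fix $u_0$ as in (ii) and identify $u$ with $\omega$. Let $\mathcal B$ be a small cube centred at $\omega(u_0)$, and let $2\mathcal B,3\mathcal B$ be its concentric dilates. The letter $C$ denotes constants depending only on these data.

## III. Analytical tools

For $k\in\mathbb Z^d$, $k\cdot\rho$ involves the first $d$ components of $\rho\in\mathbb C^3$. If $d=2$, vectors of $\mathbb C^2$ are given a zero third component. Write $\|x\|=\operatorname{dist}(x,\mathbb Z)$. For $0<\gamma<\frac12$ consider the condition

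$$\|k\cdot\rho\|\ge\gamma|k|^{-104}.\tag{3}$$

We call $\rho\in3\mathcal B$ *Diophantine* if (3) holds for all $k\neq0$, and we then put $q=\infty$. We call it *doubly resonant* if:

- $\rho_1=p/q$ and $\rho_2=p'/q'$ in lowest terms, with $q$ large, $\gcd(q,q')=1$ and $1.1\,q\le q'\le1.2\,q$;
- (3) holds for all $k$ outside the lattice generated by $q\mathbf e_1$ and $q'\mathbf e_2$.

Introduce action parameters $c\in\mathbb C^d$, and put $Y=zw-c$ and $P_r=\{|z|,|w|\le r,\ |c|\le r^2\}$.

**Proposition III.1.** *There is $R=\gamma/C$ with the following property. For every Diophantine or doubly resonant $\rho$ there are a function $V_\rho(c)\in\mathbb C^d$ and a canonical transformation $\Phi_\rho(z,w,t;c)$, holomorphic on $P_R$, $2\pi$-periodic in $t$ and real for real $c$. At the parameter $\omega=\rho+V_\rho(c)$, $\Phi_\rho$ transforms (2), up to a function of $c$, into*

$$\rho\cdot Y+\tfrac12Y\cdot T_\rho(c)Y+K_3+\Big[A(zw,c)z_1^qe^{-ipt}+B(zw,c)z_2^{q'}e^{-ip't}+\text{c.c.}\Big]+K_* .\tag{4}$$

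*The last two terms are absent if $q=\infty$. On $P_r$, $r\le R$,*

$$|K_3|\le\gamma^{-C}|Y|^3,\qquad|A|\le R^{-q},\qquad|B|\le R^{-q'},\qquad|K_*|\le(r/R)^{2q-4},\tag{5}$$

$$|V_\rho+T(\rho)c|\le\gamma^{-C}r^4,\qquad|\Phi_\rho-\mathrm{id}|\le\gamma^{-C}r^5,\qquad|T_\rho-T(\rho)|\le\gamma^{-C}r^2 .\tag{6}$$

*If $\rho^*$ is Diophantine, then on $P_r$*

$$|V_\rho-V_{\rho^*}|+|\Phi_\rho-\Phi_{\rho^*}|\le\gamma^{-C}r^2\big(|\rho-\rho^*|+2^{-q}\big).\tag{7}$$

**Proof.** Put $\omega=\rho-T(\rho)c+s$, with an auxiliary parameter $s\in\mathbb C^d$. Give weight $1$ to $z,w$ and weight $2$ to $c,s$. For a Taylor–Fourier series let

$$\|f\|_R=\sum|\text{coefficient}|\,R^{\rm weight}e^{\sigma_0|l|},$$

where $l$ is the Fourier index in $t$ and $\sigma_0>0$ is small and fixed. Dropping a function of $(c,s)$,

$$K=\rho\cdot zw+s\cdot Y+\tfrac12Y\cdot T(\rho)Y+f,$$

where $f$ has weight $\ge6$ and $\|f\|_{R_0}\le CR_0^6$ for small $R_0$.

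Let $\mathfrak J$ be the ideal generated by the $Y_j$ and $s_j$. Substituting $c=zw-Y$, let $f^{(j)}$ be the part of $f$ of degree $j$ in $(Y,s)$. If all weights in $f$ are less than $2D$, then $\|f^{(j)}\|\le CD^2\|f\|$ for $j\le2$.

Let $\mathcal L$ be the derivative along the linear flow. It multiplies $z^\alpha w^{\alpha'} e^{ilt}$ by $i((\alpha-\alpha')\cdot\rho+l)$ and treats $Y,c,s$ as constants. Call a monomial *average* if $\alpha=\alpha'$ and $l=0$, *resonant* if it is another element of $\ker\mathcal L$, and *non-resonant* otherwise. This splitting commutes with $f\mapsto f^{(j)}$.

Call $f$ *normal* if its non-resonant part lies in $\mathfrak J^3$ and its average part $\bar f(I,c,s)$ satisfies

$$g(c):=\partial_I\bar f(c,c,0)=0 .$$

*The step.* Suppose that the terms of $f$ of weight $<D$ are normal and contain no resonant monomial. Modulo $\mathfrak J^3$ and functions of $(c,s)$, the terms of $K-\rho\cdot zw$ of weight $<D$ then have the form $Y\cdot M(c)s+\frac12Y\cdot\widetilde T(c)Y$, with $M(0)=\mathrm{Id}$.

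Let $D<D'\le2D-4$, and let $f_*$ denote, at each moment, the terms of $f$ with weight in $[D,D')$. We perform four operations in order.

- For $j=0$, and then for $j=1$, apply the Lie transformation generated by $\chi$, where $-\mathcal L\chi$ is the non-resonant part of $f_*^{(j)}$.
- Replace $s$ by $s-M(c)^{-1}g(c)$, where $g$ is computed from $f_*$.
- Apply the first operation with $j=2$.

For $\chi\in\mathfrak J^j$, the brackets of $\chi$ with the terms of $K-\rho\cdot zw$ of weight $<D$ lie in $\mathfrak J^{j+1}$. All other new terms, apart from $\mathcal L\chi$, have weight $\ge2D-2$. The translation of $s$ has weight $\ge D-2$. Modulo weight $\ge2D-4$, it adds $-g\cdot Y$, a function of $(c,s)$, and an element of $\mathfrak J^2$. Hence after the four operations all terms of weight $<D'$ are normal. Those of weight $<D$ have not changed.

*Estimates.* Let $E$ be the norm of $f$ at the current radius, and write $\theta_D$ for quantities bounded by $CD^Ce^{-\sqrt D}$. Before each operation, shrink the radius by the factor $e^{-1/\sqrt D}$. The norm of $f_*$ is then at most $e^{-\sqrt D}E$. As long as the radius is comparable to $R_0$ and $\|M-\mathrm{Id}\|\le\frac12$, this gives

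$$\|\mathcal L\chi\|\le\theta_DE,\qquad\|\chi\|\le\theta_DE/\gamma,\qquad\|M^{-1}g\|\le\theta_DE/R_0^2 .$$

Shrink by the same factor again to apply Cauchy's estimates. If $E\le R_0^5$ and $R_0\le\gamma/C$, the Lie and Taylor series converge. Since $\|K-\rho\cdot zw\|\le CR_0^4$, each operation multiplies $E$ by at most $1+\theta_D$.

We take $D=6,8,12,20,\dots$. Then $\sum D^{-1/2}$ and $\sum\theta_D$ converge, so the radius stays above $R_0/C$ and $E\le CR_0^6$. Terms already normalized are never changed again. With one more shrinking per step we therefore get $\|M-\mathrm{Id}\|\le\sum\theta_D\,R_0^2$. Both provisional assumptions thus hold for $R_0=\gamma/C$.

In the Diophantine case we iterate indefinitely. In the doubly resonant case, resonant monomials have degree $\ge q$. We stop at $D'=q$ and make one last step, from $q$ to $2q-4$. The resonant monomials of weight $<2q-4$ have $\alpha-\alpha'=\pm q\mathbf e_1$ or $\pm q'\mathbf e_2$. Setting $s=0$ and reducing the radius by a fixed factor gives (4)–(6).

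*Dependence on $\rho$.* The construction stopped at weight $n$ uses (3) only for $0<|k|<n$, and works for complex $\rho$. The components of $V$ and $\Phi$ of weight $n-3$ are holomorphic in $\rho$, and are the same if one stops later.

With $\gamma/2$ in place of $\gamma$, this applies on the ball of radius $\gamma n^{-105}/C$ about $\rho^*$. So, for $n\le q$, the components at $\rho$ and at $\rho^*$ differ in norm by at most $\gamma^{-C}n^{105}|\rho-\rho^*|$. This follows from Cauchy's estimate if $\rho$ lies in half of the ball, and from the uniform bound otherwise. Summing over $n$ on a radius four times smaller gives (7). ∎

## IV. The size of the resonant coefficients

### A. An invariant that survives at zero mass

The symplectic form degenerates when a mass vanishes. We therefore describe $A(0,0)$ and $B(0,0)$ without using it.

Let $F$ be a holomorphic germ fixing $0\in\mathbb C^n$, $n\le6$. Suppose that a primitive $q$-th root of unity $\lambda$ and its inverse are simple eigenvalues of $DF(0)$, and that $\lambda^j$ is not an eigenvalue for $2\le j\le q-2$. Let $v$ be an eigenvector for $\lambda$, and $\ell$ a left eigenvector for $\lambda^{-1}$. There is a unique polynomial $\phi(\xi)=v\xi+\dots+\phi_{q-2}\xi^{q-2}$ with

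$$F(\phi(\xi))-\phi(\lambda\xi)=\mathbf r\,\xi^{q-1}+O(\xi^q).$$

We call $\mathrm{Ob}=\ell(\mathbf r)$ the *obstruction*.

Adding a term $\phi_{q-1}\xi^{q-1}$ changes $\mathbf r$ by $(DF(0)-\lambda^{-1})\phi_{q-1}$, which $\ell$ annihilates. So $\mathrm{Ob}$ is unchanged by conjugacy, and by restriction to an invariant submanifold tangent to both eigenlines. All our eigenvectors have norms between $1/C$ and $C$, so their choice affects $\mathrm{Ob}$ by a factor between $C^{-q}$ and $C^q$. We write $\asymp$ for equality of moduli up to such a factor.

Let $\mathrm{Ob}_j$ be the obstruction of the planar return map for $\lambda=e^{2\pi i\rho_j}$. Take $c=0$ in (4). On the $z_1$-axis the equations are, up to $O(z_1^q)$,

$$\dot z_1=i\rho_1z_1,\qquad\dot w_1=-iqA(0,0)z_1^{q-1}e^{-ipt},$$

and the other components vanish. The obstruction thus has modulus $2\pi q|A(0,0)|$ in these coordinates. The same argument applies on the $z_2$-axis. The planar reduced level is invariant both for the period map of $K$ and for $F$. Hence, at $\omega=\rho$,

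$$A(0,0)\asymp\mathrm{Ob}_1,\qquad B(0,0)\asymp\mathrm{Ob}_2 .\tag{8}$$

**Lemma IV.1.** *Let $|F|\le C$ on a ball of radius $1/C$. Suppose that $|\lambda^j-1|\ge\gamma j^{-104}$ for $0<j<q$, and that $|\lambda^j-\lambda'|\ge\gamma(j+1)^{-104}$ for $2\le j\le q-2$ and every eigenvalue $\lambda'$. Then $|\mathrm{Ob}|\le\gamma^{-Cq}$.*

The proof is in the Appendix. For doubly resonant $\rho$, the hypotheses hold for both $\mathrm{Ob}_j$ along the whole curve $u(\rho_1,\rho_2,\psi)$, and for nearby complex $\psi$, because the spectrum is constant there.

### B. The restricted problem

Let $m_2=0$ and $m_1=\mu$. The invariant manifold $\zeta_1=\bar\zeta_1=0$, $L_1=\text{const}$, carries the circular restricted problem and contains $\mathcal O_u$. For complex $|\mu|<\mu_*$, choose $\nu=\nu(\mu)$ so that the massless planet has frequency exactly $p/q$. By the implicit function theorem, $\mu_*$ depends only on $\mathcal I$. We take $\mu_0$ so small that $|\mu_j|<\mu_*/2$. Let $\mathrm{Ob}_{p/q}(\mu)$ be the corresponding obstruction, which is holomorphic in $\mu$.

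**Lemma IV.2.** *For $p\ge2$ one has $\mathrm{Ob}_{p/q}(0)=0$ and $|\mathrm{Ob}_{p/q}'(0)|\ge C^{-q}$.*

**Proof.** Fix the Jacobi constant and write $\zeta=\zeta_2$, $\Gamma=\zeta\bar\zeta$. The Hamiltonian with time $t$ is

$$K_0(\Gamma)+\frac{\mu}{n_1-n_2}\Big(v_1\cdot v_2-\frac1{|x_1-x_2|}\Big)+O(\mu^2),$$

where $K_0$ may depend on $\mu$. Normalize it up to degree $q$ by transformations $O(\mu)$-close to the identity. At first order in $\mu$ this adds an expression $\partial_t\chi+\{\chi,K_0\}$, which contains no term $\zeta^qe^{-ipt}$. As in (8), it remains to bound from below the coefficient of $\zeta^qe^{-ipt}$ in the bracket at $\bar\zeta=0$. The term $v_1\cdot v_2$ contains only the harmonics $e^{\pm it}$, so it does not contribute.

Let $e,\mathsf E,\theta$ be the eccentricity, eccentric anomaly and true longitude of the outer planet, with $a_2=1$. Put $\xi=\frac e2e^{i\mathsf E}$. The condition $\bar\zeta=0$ means $\frac e2e^{-i\mathsf E}=0$, and Kepler's formulae reduce to

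$$\zeta/\sqrt2=\xi e^{-\xi},\qquad|x_2|=1-\xi,\qquad e^{i(\theta-\lambda_2)}=\frac{e^\xi}{1-\xi}.$$

The Legendre polynomials satisfy $P_n(\cos S)=\sum_kP_{n,k}e^{ikS}$, with $P_{n,k}\ge0$ and $P_{p,p}=4^{-p}\binom{2p}p\ge\frac1{2p+1}$. With $\alpha=a_1/a_2$, the coefficient of $e^{-ipt}$ in $|x_1-x_2|^{-1}$ is

$$\sum_{n\ge p}\alpha^nP_{n,p}\,(1-\xi)^{-n-1-p}e^{p\xi}.$$

By Lagrange inversion, the coefficient of $(\zeta/\sqrt2)^q$ in this sum equals

$$\sum_{n\ge p}\alpha^nP_{n,p}\,[\xi^q]\Big((1-\xi)^{-n-p}e^{(p+q)\xi}\Big).$$

No term is negative, and the first is at least $\alpha^p/(2p+1)$. Since $p\le Cq$, the lemma follows. ∎

### C. Back to the physical masses

We use Cartan's minimum modulus theorem [20, Ch. I, Thm. 11]. A chain of discs gives it the following form.

**Cartan's lemma.** *Let $\mathcal C$ be a compact subset of a domain $\Omega\subset\mathbb C$. Let $g$ be holomorphic on $\Omega$, with $|g|\le e^L$ and $\max_{\mathcal C}|g|\ge e^{-L}$, where $L\ge1$. Then, for $0<\eta<\frac12$, one has $|g|\ge\eta^{CL}$ on $\mathcal C$ outside at most $CL$ discs whose radii add up to at most $\eta$. Here $C=C(\Omega,\mathcal C)$.*

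For the rest of the paper $r$ is small and

$$\eta=\eta(r)=\exp\big(-|\log r|^{1/5}\big),\qquad\gamma=\eta^{22}.\tag{9}$$

Thus $\gamma^{-C}=r^{-o(1)}$.

Choose $\kappa\in(1.1,1.2)$ with $\kappa T_{12}/T_{11}\notin\mathbb Z$ at $u_0$. Let $\mathcal F_N$ be the set of pairs $\mathsf f=(p/q,p'/q')$, in lowest terms and in the projection of $3\mathcal B$, with

$$\gcd(q,q')=1,\qquad N\le q\le(1+\iota)N,\qquad\kappa N\le q'\le\kappa(1+\iota)N.$$

We fix $\iota>0$ and $\mathcal B$ so small that $q'/q\in[1.1,1.2]$ and $\|q'T_{12}/(qT_{11})\|\ge1/C$ on $3\mathcal B$.

Let $\mathcal E_{\mathsf f}$ be the set of $(\rho_3,c)$ such that $\rho=(\mathsf f,\rho_3)$ is doubly resonant, $c\in[0,2r^2]^d$, and

$$\min\{|A(c,c)|,|B(c,c)|\}<r^{q/1000}.$$

**Proposition IV.1.** *For $r$ small and $N\ge\eta^{-2}$,*

$$\sum_{\mathsf f\in\mathcal F_N}\operatorname{meas}\mathcal E_{\mathsf f}\le C\eta\,r^{2d}N^4 .$$

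**Proof.** We treat $A$; the argument for $B$ is the same. Only pairs $\mathsf f$ that belong to some doubly resonant vector matter, and Lemma IV.1 applies to them. Put $\mathsf L=|\log\eta|$. We apply Cartan's lemma three times.

*In the mass.* Fix $p/q$ and consider $\mathrm{Ob}_{p/q}(\mu)/\mu$. By Lemmas IV.1 and IV.2, its modulus is at least $e^{-Cq\mathsf L^2}$ on $[-\mu_*/2,\mu_*/2]$, outside at most $CN\mathsf L$ intervals of total length at most $2\eta$.

The fractions $p'/q'$ are $1/(4N^2)$-separated. By Proposition II.1(iii), the numbers $\mu_1(p/q,p'/q')$ are $1/(CN^2)$-separated and bounded away from $0$. Hence at most $C(\eta N^2+N\mathsf L)\le C\eta N^2$ of them lie in the exceptional intervals. We discard the corresponding pairs $\mathsf f$, at most $C\eta N^4$ in all.

*Along the curve.* For each remaining $\mathsf f$, consider $\psi\mapsto\mathrm{Ob}_1(u(\mathsf f,\psi))$. With a holomorphic choice of eigenvectors, it is holomorphic on a fixed neighbourhood of a real interval of length $4\pi$, and bounded there by $e^{Cq\mathsf L}$. At the point with $m_2=0$, $m_1=\mu_1$, its modulus is at least $e^{-Cq\mathsf L^2}$. So its modulus is at least $e^{-Cq\mathsf L^3}$ outside a set of real $\psi$ of measure at most $2\eta$.

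On $3\mathcal B$ we have $\partial\psi/\partial\omega_3\neq0$. By (8), $|A(0,0)|\ge e^{-Cq\mathsf L^3}$ except for a set of $\rho_3$ of measure at most $C\eta$.

*In the actions.* For each remaining $\rho_3$, and $c\in[0,2r^2]^d$ with $\max c_j=2r^2$, consider $\varsigma\mapsto A(\varsigma c,\varsigma c)$ on $|\varsigma|<2$. It is bounded by $R^{-q}\le e^{Cq\mathsf L}$. Integrating over rays, we obtain $|A(c,c)|\ge e^{-Cq\mathsf L^4}$ outside a set of $c$ of measure at most $C\eta r^{2d}$.

Since $\mathsf L^4=|\log r|^{4/5}$, this lower bound exceeds $r^{q/1000}$ for small $r$. ∎

## V. Instability at a double resonance

**Proposition V.1.** *Fix $r$ small. Let $\rho=(\mathsf f,\rho_3)$ be doubly resonant, with $\mathsf f\in\mathcal F_N$. Let $c\in[\eta r^2/2,2r^2]^d$ and $(\rho_3,c)\notin\mathcal E_{\mathsf f}$. If $N$ is large enough, depending on $r$, then the Hamiltonian (4) has a whiskered torus and a compact invariant set of positive entropy in $\{|Y|\le r^{0.49q}\}$.*

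In this section $o(1)$ refers to $N\to\infty$. If $d=2$, all variables with index $3$ are omitted.

### A. Two coupled pendulums

Put $z_j=\sqrt{c_j+Y_j}\,e^{i\varphi_j}$. At $Y=0$ the two harmonics in (4) have amplitudes $\mathfrak a=2|A(c,c)|c_1^{q/2}$ and $\mathfrak b=2|B(c,c)|c_2^{q'/2}$. By (5), (9) and the hypothesis,

$$r^{1.01q}\le\mathfrak a\le r^{0.99q},\qquad r^{1.01q'}\le\mathfrak b\le r^{0.99q'}.$$

On $|Y|\le\eta r^2/4$, $|\operatorname{Im}\varphi|\le1$, we have $|z|,|w|\le5r$, so the harmonics are $O(r^{0.99q})$. Restrict now to $|Y|\le r^{0.49q}$. By (5) and Schwarz's lemma, $K_3$, $K_*$ and the dependence of the harmonics on $Y$ contribute at most $r^{1.46q}$.

On the universal cover introduce

$$\theta_1=q\varphi_1-pt+\text{const},\qquad\theta_2=q'\varphi_2-p't+\text{const},\qquad\theta_3=q(\varphi_3-\rho_3t),$$

with conjugate actions $J=(Y_1/q,Y_2/q',Y_3/q)$. Up to the error above, the Hamiltonian is $\frac12Y\cdot T_\rho(c)Y+\mathfrak a\cos\theta_1+\mathfrak b\cos\theta_2$.

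We complete the squares by a triangular canonical change with $\theta_1=x_1$ and $\theta_2=x_2+bx_1$, where $b=q'T_{12}/(qT_{11})$ and $T=T_\rho(c)$. We divide the actions by $\sqrt{\mathfrak a/|T_{11}|}/q$ and multiply time by $\pm q\sqrt{\mathfrak a|T_{11}|}$, keeping the name $t$. After adjusting the constants in $\theta_1,\theta_2$, we obtain

$$\mathcal H=\tfrac12y_1^2+\cos x_1-1+\tfrac12e_2y_2^2+\frac{\varepsilon}{e_2}\cos(x_2+bx_1)+\tfrac12e_3y_3^2+\mathcal R(x,y,t).\tag{10}$$

Here $1/C\le|e_j|\le C$, $|b|\le C$, $\|b\|\ge1/C$, and

$$\varepsilon=|e_2|\mathfrak b/\mathfrak a\in[r^{0.23q},r^{0.07q}].$$

The remainder has two properties.

**(R1)** On $|y|\le10$, $\mathcal R$ and any fixed number of its derivatives in $(x,y)$ are $O(r^{0.45q})$, hence $O(\varepsilon^{3/2})$.

**(R2)** $\mathcal R$ is invariant under a group $\mathcal G$ of translations of $(t,x_3)$ which is $o(1)$-dense.

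To see (R2), shift the original $(t,\varphi)$ by $2\pi(nqq',npq',np'q,n')$, with $n,n'\in\mathbb Z$. This fixes $x_1,x_2$, shifts $x_3$ by $2\pi q(n'-nqq'\rho_3)$, and shifts the new time by $n$ times a non-zero exponentially small number.

By Dirichlet's theorem and (3), some $n\le q^2$ satisfies $\gamma q^{-C}\le\|nqq'\rho_3\|\le q^{-2}$. Its multiples up to $q^C/\gamma$ give a $(2\pi/q)$-dense set of shifts of $x_3$, with time shifts $o(1)$. So any translation can be approximated, first in $t$ and then in $x_3$.

### B. The slow pendulum

Put $\delta=\sqrt\varepsilon$ and $\mathfrak s=\operatorname{sgn}(e_2e_3)$; if $d=2$, set $e_3=e_2$. While $x_1$ rests near $2\pi i$, with $i\in\mathbb Z$, the angle $\Theta=x_2+2\pi bi$ approximately obeys $\Theta''=\sin\Theta$ in the slow time $\delta t$. A turn of $x_1$ is instantaneous on this scale and adds $2\pi b$ to $\Theta$.

Since $b\notin\mathbb Z$, we can choose $\Theta_-\in-\pi b+\pi\mathbb Z$ with $\mathfrak s\sin\Theta_->0$. Then

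$$\Theta_+:=\Theta_-+2\pi b\equiv-\Theta_-\pmod{2\pi}.$$

Let $E=\frac12\Theta'^2+\cos\Theta$ and $\mathsf p(\Theta,E)=\sqrt{2(E-\cos\Theta)}$. Fix $E_0$ close to $1$, with $\mathfrak s(E_0-1)>0$.

Let $\sigma\in\{1,2\}$, let $\xi,\xi'$ be small, and let $E$ be near $E_0$. Consider the arc of energy $E$ that leaves $\Theta_++\xi$ with positive velocity, and ends at its $(\sigma+1)$-th passage with positive velocity through $\Theta_-+\xi'$ mod $2\pi$. Its duration $\tau_\sigma(\xi,\xi',E)$ is the time of the first passage plus $\sigma$ periods.

- If $\mathfrak s=1$, the pendulum rotates, and $\partial_E\tau_\sigma<0$.
- If $\mathfrak s=-1$, it librates. Since $\sin\Theta_+>0$, the first passage precedes any turning point, so its time has bounded derivative as $E\to1$. The derivative of the period tends to $+\infty$. Hence $\partial_E\tau_\sigma>0$ for $E_0$ close to $1$.

In both cases $\mathfrak s\,\partial_E\tau_\sigma<0$. The arc is therefore a non-degenerate solution of the Dirichlet problem with data $(\xi,\xi',\tau)$. Its action $\mathcal S_\sigma=\int(\frac12\Theta'^2-\cos\Theta)$ satisfies

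$$\partial_\tau\mathcal S_\sigma=-E,\qquad\partial_\xi\mathcal S_\sigma=-\mathsf p(\Theta_++\xi,E),\qquad\partial_{\xi'}\mathcal S_\sigma=\mathsf p(\Theta_-+\xi',E).$$

Put $v=\tau-\tau_\sigma(\xi,\xi',E_0)$ and $W_\pm(\xi)=\int_0^\xi\mathsf p(\Theta_\pm+\varsigma,E_0)\,d\varsigma$. Taylor's formula in $v$ gives

$$\mathcal S_\sigma+E_0\tau=\text{const}_\sigma+W_-(\xi')-W_+(\xi)+\mathfrak s\,k_\sigma(\xi,\xi',v)\,v^2,\qquad 1/C\le k_\sigma\le C.\tag{11}$$

The function $W=W_--W_+$ has $W'(0)=0$ and $W''(0)=2\sin\Theta_-/\mathsf p(\Theta_-,E_0)$. Hence

$$\mathfrak sW(\xi)\ge\xi^2/C .\tag{12}$$

Fix a small $\varkappa>0$, independent of $N$, such that (11) and (12) hold for $|\xi|,|\xi'|,|v|\le\varkappa$. We also require that, for such data, the ranges of $\tau$ for $\sigma=1$ and $\sigma=2$ are at distance at least $1$.

### C. Orbit segments

**Lemma V.1.** *Let $i\in\mathbb Z$, $\sigma\in\{1,2\}$ and $|\xi|,|\xi'|,|v|,|\Delta|\le\varkappa$. For any initial values of $t$ and $x_3$ there is a solution of (10), of duration $\tau/\delta$, along which:*

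- *$x_1$ goes from $(2i-1)\pi$ to $(2i+1)\pi$;*
- *$x_2+2\pi bi$ joins the ends of any prescribed lift of the arc;*
- *$x_3$ increases by $\Delta$.*

*The solution is locally unique and depends smoothly on the data. It satisfies $|y_2|+|y_3|=O(\delta)$ and $y_1=2\operatorname{sech}t_*+o(1)$, where $t_*$ is the time to the nearer end. Its action is*

$$S=\int(y\cdot dx-\mathcal H\,dt)=8+\delta\Big(\frac{\mathcal S_\sigma}{e_2}+\frac{\Delta^2}{2e_3\tau}\Big)+O(\varepsilon).\tag{13}$$

**Proof.** As an approximate solution take the arc for $\Theta$, uniform motion for $x_3$, and the monotone solution $X(t)$ of $\ddot X=\sin X$ with the given ends for $x_1$. The function $X$ is exponentially close, in $1/\delta$, to two halves of a separatrix. Its action is $8$, up to an exponentially small error.

The Dirichlet problem for the linearized equations along $X$ has an inverse bounded in the sup norm, uniformly in the duration. Indeed, along each half separatrix there is an exponential dichotomy, and the decaying solution $2\operatorname{sech}t_*$ does not vanish at the end point.

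For $(x_2,y_2/\delta,x_3,y_3/\delta)$ we use the slow time. By non-degeneracy of the arc, the linearized Dirichlet problem has an inverse bounded from $L^1$ to $L^\infty$. Moreover $X-2\pi i$ has $L^1$ norm $O(\delta)$ in the slow time.

Let $h_1$ and $h_2$ be the corrections to the fast and to the slow variables. By (R1), they solve a fixed point problem whose two components are bounded by

$$C(\varepsilon+|h_1|^2)\qquad\text{and}\qquad C(\delta+|h_1|+|h_2|^2).$$

On the set $|h_1|\le C\varepsilon$, $|h_2|\le C\delta$, the first component has Lipschitz constant $O(\varepsilon)$. The second has Lipschitz constants $O(1)$ in $h_1$ and $O(\delta)$ in $h_2$. The map is therefore a contraction for the norm $\max(|h_1|/\delta,|h_2|)$.

The approximate solution is critical for the action of the uncoupled system. So the corrections change that action only at second order, by $O(\delta^3)$. The coupling contributes $O(\varepsilon)$, and $\mathcal R$ contributes $O(\varepsilon^{3/2}/\delta)=O(\varepsilon)$. ∎

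### D. Positive entropy

Given a word $\sigma_0,\dots,\sigma_{n-1}$, form a chain of $n$ segments. The $i$-th has data $(\sigma_i,\xi_i,\xi_{i+1},v_i,\Delta_i)$, with $\xi_0=\xi_n=0$. The first starts at $t=x_3=0$. Each of the others starts at the time and position where the previous one ends; this is possible because $\Theta_+=\Theta_-+2\pi b$. By (11) and (13),

$$\mathcal A:=\operatorname{sgn}(e_3)\sum_i\Big(\frac{S_i}\delta+\frac{E_0\tau_i}{e_2}\Big)=\text{const}+\sum_i\Big(\frac{\mathfrak sW(\xi_i)+k_{\sigma_i}v_i^2}{|e_2|}+\frac{\Delta_i^2}{2|e_3|\tau_i}+\epsilon_i\Big).$$

Here $|\epsilon_i|\le C\delta$. The error $\epsilon_i$ depends only on the $i$-th segment, and is unchanged when that segment is translated by an element of $\mathcal G$.

Minimize $\mathcal A$ over the box $|\xi_i|,|v_i|,|\Delta_i|\le\varkappa$. We claim that, for large $N$ independently of $n$, the minimum is interior.

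- Suppose $|v_i|=\varkappa$ or $|\Delta_i|=\varkappa$. By (R2), we can translate the end of segment $i$, together with all later segments, by an element of $\mathcal G$ that makes $v_i,\Delta_i=o(1)$. Only the $i$-th summand changes.
- Suppose $|\xi_i|=\varkappa$. Set $\xi_i=0$, and use two such translations to make $v$ and $\Delta$ of size $o(1)$ on segments $i-1$ and $i$. Only two summands change.

In either case, by (11) and (12), $\mathcal A$ decreases by at least $\varkappa^2/C-o(1)>0$. This proves the claim.

Now use as independent variables the values of $t,x_2,x_3$ at the junctions. The sum $\sum\tau_i$ depends only on the final time. Criticality therefore says that $\mathcal H,y_2,y_3$ are continuous at each junction. So is $y_1$, because it is close to $2$ there and $\partial_{y_1}\mathcal H>0$. The chain is thus a true orbit.

By compactness in the original phase space, every sequence in $\{1,2\}^{\mathbb Z}$ is realized by an orbit staying in $\{|y|\le3\}$. Along it, $y_1\ge3/2$ at the junction times $t_i$, and $y_1\le1$ at distance at least $2$ from these times. The gap $t_{i+1}-t_i$ determines $\sigma_i$, with a margin of $1/\delta$.

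Hence two such orbits, started at $t_0$ and having different words $\sigma_0,\dots,\sigma_{n-1}$, differ in $y_1$ by at least $1/2$ within time $Cn/\delta$. The function $y_1$ is continuous on phase space. So the maximal invariant subset of $\{|y|\le3\}$ has entropy at least $\delta\log2/C$, in the time of (10).

### E. Whiskered tori

We use two classical theorems, for a fixed large $k$.

- A compact normally hyperbolic cylinder whose inner dynamics has subexponential growth persists under small $C^{k+1}$ perturbations. The new cylinder is locally invariant, its $C^k$ displacement is bounded by a constant times the perturbation, and it carries strong stable and unstable fibres [21].
- An exact symplectic map that is $C^k$-close to an integrable map with non-degenerate twist has invariant Lagrangian tori with Diophantine rotation [22].

Consider the iterate of the period map over an original time which is a multiple of $2\pi q$, and whose length in the new time lies in $[1,2]$. Near $x_1=0$ use coordinates $(x_1,y_1,\hat\varphi,\hat y)$. Here $\hat\varphi\in\mathbb T^{d-1}$ is $(\varphi_2,\varphi_3)$ minus the multiple of $x_1$ that makes it a function of $(x_2,x_3,t)$. The vector $\hat y$ is linear in $(y_2,y_3)$, and the symplectic form is $dy_1\wedge dx_1+q\,d\hat y\wedge d\hat\varphi$.

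By (10), this iterate is $O(q^C\varepsilon)$-close, in any fixed $C^k$ norm, to the product of a time map of the pendulum with

$$(\hat\varphi,\hat y)\mapsto(\hat\varphi+\text{const}+q^{-1}\hat T\hat y,\ \hat y),\qquad|\hat T^{\pm1}|\le C.$$

So the cylinder $x_1=y_1=0$ persists. The restricted map is exact symplectic. The restricted Liouville form, divided by $q$, is $O(q^C\varepsilon)$-close to the standard one, so Moser's deformation method gives Darboux coordinates equally close to $(\hat\varphi,\hat y)$.

The $q$-th iterate of the restricted map is then $O(q^C\varepsilon)$-close to an integrable map with twist $\hat T$. Since $q^C\varepsilon\to0$, it has Diophantine $(d-1)$-tori. Such a torus is minimal for an iterate of the period map, so its images are equal or disjoint. Its orbit under the flow is therefore a $d$-torus, and the strong fibres provide its whiskers. This completes the proof of Proposition V.1. ∎

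## VI. Proof of Theorem II.1

Let $\mathcal D$ be the set of $\rho^*\in2\mathcal B$ with $\|k\cdot\rho^*\|\ge\eta|k|^{-4}$ for all $k\ne0$. Its complement in $2\mathcal B$ has measure at most $C\eta$. For $\rho^*\in\mathcal D$ and $c^*\in[\eta r^2,r^2]^d$, Proposition III.1 gives a maximal torus

$$\mathcal T(\rho^*,c^*)=\Phi_{\rho^*}(\{Y=0\})\qquad\text{at the parameter}\qquad\omega=\rho^*+V_{\rho^*}(c^*).$$

### A. Nearby double resonances

Put $h=N^{-1/2}$, and call $\mathsf f\in\mathcal F_N$ *near* $\rho^*$ if $|\mathsf f-(\rho_1^*,\rho_2^*)|_\infty\le h$.

For large $N$, at least $h^2N^4/C$ pairs are near $\rho^*$. Indeed, an interval of length $2hq$ contains $2h\phi(q)+O(q^{1/10})$ integers prime to $q$, where $\phi$ is Euler's function. Moreover $\sum\phi(q)\phi(q')\ge N^4/C$ over the coprime pairs in our ranges, because such pairs have positive density and $q/\phi(q)$ has bounded mean.

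If $\mathsf f$ is near $\rho^*$, then $\rho=(\mathsf f,\rho_3^*)$ is doubly resonant. To check (3), let $k$ lie outside the resonant lattice.

- If $|k|^5\le\eta/(2h)$, then $\|k\cdot\rho\|\ge\frac12\eta|k|^{-4}$.
- Otherwise $N\le4|k|^{10}/\eta^2$. If $k_3=0$, then $\|k\cdot\rho\|\ge1/(qq')$. If $k_3\ne0$, then
$$\|k\cdot\rho\|\ge\frac{\|qq'k_3\rho_3^*\|}{qq'}\ge\eta(qq')^{-5}|k|^{-4}.$$

Since $qq'\le4N^2$, (3) holds in all cases with $\gamma=\eta^{22}$.

By (6) and (7), for large $N$ the equation

$$\rho+V_\rho(c)=\rho^*+V_{\rho^*}(c^*)$$

has a solution $c$ with $|c-c^*|\le Ch$. This places the resonance at the same masses, and on the same level, as $\mathcal T(\rho^*,c^*)$. For fixed $\rho^*$ and $\mathsf f$, the map $c^*\mapsto c$ is injective, with Jacobian at least $1/C$.

### B. Most tori are interlaced

Let $Z_n$ be the set of $(\rho^*,c^*)$ such that $(\rho_3^*,c)\in\mathcal E_{\mathsf f}$ for every $N\ge n$ and every $\mathsf f\in\mathcal F_N$ near $\rho^*$. Integrate the number of such $\mathsf f$ over $Z_n$. For large $N$, Fubini's theorem and Proposition IV.1 give

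$$\frac{h^2N^4}C\operatorname{meas}Z_n\le Ch^2\sum_{\mathsf f\in\mathcal F_N}\operatorname{meas}\mathcal E_{\mathsf f}\le Ch^2\eta\,r^{2d}N^4 .$$

The sets $Z_n$ increase, so their union has measure at most $C\eta r^{2d}$.

Outside this union, Proposition V.1 applies for infinitely many $N$. By (7), the resulting whiskered tori and sets of positive entropy lie in arbitrarily small neighbourhoods of $\mathcal T(\rho^*,c^*)$. That torus is therefore interlaced. The pairs $(\rho^*,c^*)$ obtained in this way fill $2\mathcal B\times[0,r^2]^d$ up to measure $C\eta r^{2d}$.

### C. Measure in phase space

By (6) and (7), for fixed $c$ the map $\rho\mapsto\rho+V_\rho(c)$ differs from the identity on $\mathcal D$ by a map of size and Lipschitz constant at most $r$. Extend it to a bi-Lipschitz homeomorphism of $\mathbb R^3$ close to the identity. The image of $2\mathcal B$ then covers $\mathcal B$.

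Let $E_\omega\subset[0,r^2]^d$ be the set of $c$ for which the construction yields an interlaced torus at the parameter $\omega$. We obtain

$$\int_{\mathcal B}e_r(\omega)\,d\omega\le C\eta(r),\qquad e_r(\omega):=r^{-2d}\operatorname{meas}\big([0,r^2]^d\setminus E_\omega\big).\tag{14}$$

On $E_\omega$ the frequency $\rho$ is a Lipschitz function of $c$. For each $t$, consider the map

$$z\mapsto\Phi_{\rho(c)}(z,\bar z,t;c),\qquad c=(|z_j|^2)_j\in E_\omega .$$

It differs from the identity by a map of size at most $r^2$ and Lipschitz constant at most $r$. Extending it in the same way, we see that the interlaced tori cover the polydisc $\{|z_j|\le r/2\}$ up to relative measure $Ce_r(\omega)$.

By (9), $\sum_n\eta(2^{-n})<\infty$. So (14) implies that $e_{2^{-n}}(\omega)\to0$ for almost every $\omega\in\mathcal B$. This is density one at $\mathcal O_u$. Countably many cubes $\mathcal B$ cover $\mathcal U$ up to a null set, which proves the first assertion.

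Finally, rescale the orbits $\mathcal O_u$ to a common value of $G$. Their energy is a non-constant analytic function of $\nu$, since this is so in the Keplerian limit. The second assertion follows from Fubini's theorem. ∎

## Appendix

### 1. Proof of Proposition II.1

*Frequencies.* The two-parameter family of fixed points of $F$ keeps the eigenvalue $1$ double. Reversibility pairs the other eigenvalues with their inverses. Write the restriction of $DF$ to the spectral subspace near $e^{2\pi i\nu}$ as $e^{2\pi i\Omega(u)}$. The $2\times2$ matrix $\Omega$ is holomorphic in $u$ and equals $\nu\,\mathrm{Id}$ at $m=0$. Its eigenvalues are $\omega_1,\omega_2$.

By first order averaging, $-(n_1-n_2)\Omega$ is the Laplace–Lagrange matrix, up to a scalar matrix and $O(m^2)$; see [3–5]. Its diagonal entries are

$$g_1=\frac{m_2\,\alpha\,b^{(1)}_{3/2}(\alpha)}{4a_2L_1},\qquad g_2=\frac{m_1\,\alpha\,b^{(1)}_{3/2}(\alpha)}{4a_2L_2}.$$

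The product of its off-diagonal entries is $\vartheta^2g_1g_2$, where $\vartheta=b^{(2)}_{3/2}/b^{(1)}_{3/2}\in(0,1)$ is a ratio of Laplace coefficients. The nodal frequency is $-(g_1+g_2)$. With $\bar\omega=(\omega_1+\omega_2)/2$, this gives

$$(n_1-n_2)^2(\omega_1-\omega_2)^2=(g_1-g_2)^2+4\vartheta^2g_1g_2+O(m^3),\tag{15}$$

$$(n_1-n_2)(\omega_3-\bar\omega)=\tfrac32(g_1+g_2)+O(m^2).$$

Both $\bar\omega$ and $(\omega_1-\omega_2)^2$ are real for real $u$, and the quadratic form in (15) is positive definite. The three frequencies are thus real and distinct on $\mathcal U$. There are no resonances of order at most $3$, so (i) follows. The leading parts of the two right-hand sides are functionally independent where $g_1\ne g_2$. Hence the Jacobian of $u\mapsto\omega$ does not vanish identically.

*The curves.* Use $(\bar\omega,m)$ as coordinates, with $\bar\omega$ in a slightly larger interval than $\mathcal I$. By the analytic Morse lemma with a parameter, $(\omega_1-\omega_2)^2$ is the sum of the squares of two coordinates. We take $\psi$ to be their polar angle.

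On $m_2=0$ the matrix $\Omega$ is triangular, and the frequency of the massless planet minus the other frequency equals $-g_2/(n_1-n_2)+O(m_1^2)$. These two frequencies are therefore coordinates on the plane $m_2=0$ near $m_1=0$. Both ordered pairs $(\omega_1,\omega_2)$ and $(\omega_2,\omega_1)$ are attained, with opposite signs of $m_1$. This proves (iii).

*Torsion.* Put $m=\mu\bar m$ and divide the actions by $\mu$. At $\mu=0$, $K$ is a function $K_0$ of $\sum\Gamma_j$, with $K_0'=\nu$. On a Keplerian level, $\Lambda_2$ increases and $\Lambda_1$ decreases with $\sum\Gamma_j$, so $K_0''\ne0$.

There are no mean motion resonances of order at most $4$. First order averaging therefore gives

$$I\cdot TI=K_0''\Big(\sum I_j\Big)^2+\mu\,I\cdot T'I+O(\mu^2).$$

On the hyperplane $\sum I_j=0$, the form $(n_1-n_2)T'$ is the secular torsion. Indeed, the unitary map that diagonalizes the quadratic part preserves $\sum\Gamma_j$, and the dependence of $\Lambda$ on $\sum\Gamma_j$ contributes only terms that vanish on the hyperplane.

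Thus $T_{11}$ and $T_{12}$ are non-zero for small $\mu$. For the other minors it suffices to show that the secular torsion is, generically, non-degenerate on the hyperplane and non-zero on its line $I_3=0$. This torsion is analytic in $\alpha\in(0,1)$ and in the mass ratio. So we may let $\alpha\to0$, and then $\Lambda_2/\Lambda_1\to\infty$.

Up to an additive constant and a factor, the first limit is the quadrupolar Hamiltonian

$$(1-e_2^2)^{-3/2}\Big[(2+3e_1^2)(2-3\sin^2\mathsf i)+15e_1^2\sin^2\mathsf i\,\cos2(\varpi_1-\varpi_3)\Big],$$

where $e_j$ are now the eccentricities and $\mathsf i$ is the mutual inclination. Its quadratic part is diagonal, and its last term does not contribute to the torsion.

In the second limit $e_2\to0$. With $X=\Gamma_1/\Lambda_1$ and $Z=\Gamma_3/\Lambda_1$, we have $e_1^2=2X-X^2$ and $\cos\mathsf i=1-Z/(1-X)$. The part of degree two in $(X,Z)$ is

$$6\,(Z^2-8XZ-X^2).$$

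It is non-degenerate, and non-zero on $Z=0$.

None of the analytic functions in (ii) therefore vanishes identically on the connected set $\mathcal U$. We remove their zeros and the resonances of order at most $5$, a null set in all. Birkhoff normalization then gives (2). ∎

### 2. Proof of Lemma IV.1

The coefficient $\phi_j$ is $(\lambda^j-DF(0))^{-1}$ applied to a sum of multilinear expressions in the earlier coefficients. By Cramer's rule, this resolvent has norm at most $C\prod_{\lambda'}|\lambda^j-\lambda'|^{-1}$.

Iterating, we write $\mathrm{Ob}$ as a sum over at most $C^q$ rooted trees with $q-1$ leaves, in which every internal vertex has at least two children. Let $j(\mathsf v)$ be the number of leaves descending from a vertex $\mathsf v$. Each tree contributes at most

$$C^q\prod_{\lambda'}\prod_{\mathsf v}|\lambda^{j(\mathsf v)}-\lambda'|^{-1},$$

where $\mathsf v$ runs over the internal vertices other than the root.

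Fix $\lambda'$ and $n\ge1$. Mark $\mathsf v$ if $|\lambda^{j(\mathsf v)}-\lambda'|<\frac12\gamma(n+1)^{-104}$. By the hypotheses, a marked vertex has $j(\mathsf v)>n$, and distinct marked values of $j$ differ by more than $n$.

Hence a marked vertex with at most one maximal marked descendant has more than $n$ leaves that descend from no marked vertex below it. There are at most $q/n$ such vertices. The other marked vertices are branch points of the forest of marked vertices, so they are fewer. In all, at most $2q/n$ vertices are marked.

Taking $n=2^i$, $i\ge0$, we bound the product over $\mathsf v$ by

$$\prod_{i\ge0}\big(C\,2^{104i}/\gamma\big)^{Cq/2^i}\le\gamma^{-Cq}.$$

There are at most six eigenvalues $\lambda'$, and the lemma follows. ∎

## References

1. H. Poincaré, *Les méthodes nouvelles de la mécanique céleste*, I–III, Gauthier-Villars, 1892–1899.
2. V. I. Arnold, Small denominators and problems of stability of motion in classical and celestial mechanics, *Russian Math. Surveys* 18:6 (1963).
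3. J. Laskar and P. Robutel, Stability of the planetary three-body problem I; P. Robutel, part II, *Celestial Mech. Dynam. Astronom.* 62 (1995).
4. J. Féjoz, Démonstration du "théorème d'Arnold" sur la stabilité du système planétaire (d'après Herman), *Ergodic Theory Dynam. Systems* 24 (2004).
5. L. Chierchia and G. Pinzari, The planetary N-body problem: symplectic foliation, reductions and invariant tori, *Invent. Math.* 186 (2011).
6. G. Pinzari, On the co-existence of maximal and whiskered tori in the planetary three-body problem, *J. Math. Phys.* 59 (2018); arXiv:1611.00508.
7. G. Pinzari and X. Liu, Quantitative KAM theory, with an application to the three-body problem, *J. Nonlinear Sci.* 33 (2023), 90.
8. W. H. Jefferys and J. Moser, Quasi-periodic solutions for the three-body problem, *Astron. J.* 71 (1966).
9. M. Berti, L. Biasco and E. Valdinoci, Periodic orbits close to elliptic tori and applications to the three-body problem, arXiv:math/0304103.
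10. E. Zehnder, Homoclinic points near elliptic fixed points, *Comm. Pure Appl. Math.* 26 (1973).
11. M. Guardia, P. Martín, J. Paradela and T. M. Seara, Hyperbolic dynamics and oscillatory motions in the 3 body problem, arXiv:2207.14351.
12. J. Féjoz and M. Guardia, Secular instability in the three-body problem, *Arch. Ration. Mech. Anal.* 221 (2016).
13. A. Gorodetski and V. Kaloshin, On the Hausdorff dimension of oscillatory motions in three-body problems, arXiv:2610.25750.
14. A. Clarke, J. Féjoz and M. Guardia, Why are inner planets not inclined?, arXiv:2210.11311.
15. M.-C. Arnaud, J. E. Massetti and A. Sorrentino, On the fragility of periodic tori for families of symplectic twist maps, arXiv:2202.00313; C. Fierobe and A. Sorrentino, On the existence of periodic invariant curves for analytic families of twist maps and billiards, arXiv:2407.17090.
16. R. Pérez-Marco, Convergence or generic divergence of the Birkhoff normal form, *Ann. of Math.* 157 (2003); R. Krikorian, On the divergence of Birkhoff normal forms, *Publ. Math. IHÉS* 135 (2022).
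17. J. Moser, Convergent series expansions for quasi-periodic motions, *Math. Ann.* 169 (1967); L. H. Eliasson, B. Fayad and R. Krikorian, KAM-tori near an analytic elliptic fixed point, *Regul. Chaotic Dyn.* 18 (2013).
18. C. L. Siegel, Iteration of analytic functions, *Ann. of Math.* 43 (1942); J. Pöschel, On invariant manifolds of complex analytic mappings near fixed points, *Exposition. Math.* 4 (1986).
19. J. N. Mather, Variational construction of connecting orbits, *Ann. Inst. Fourier* 43 (1993); U. Bessi, An approach to Arnold's diffusion through the calculus of variations, *Nonlinear Anal.* 26 (1996).
20. B. Ya. Levin, *Distribution of zeros of entire functions*, American Mathematical Society, 1980.
21. N. Fenichel, Persistence and smoothness of invariant manifolds for flows, *Indiana Univ. Math. J.* 21 (1971); M. Hirsch, C. Pugh and M. Shub, *Invariant manifolds*, Lecture Notes in Math. 583, 1977.
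22. J. Pöschel, Integrability of Hamiltonian systems on Cantor sets, *Comm. Pure Appl. Math.* 35 (1982); V. F. Lazutkin, *KAM theory and semiclassical approximations to eigenfunctions*, Springer, 1993.
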